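\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\KPZ}{\mathrm{KPZ}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sN}{\mathsf{N}}

\begin{document}

\begin{center}
{\Large\bf Universal Scaling of the 1D Lattice\\[1ex] Kardar-Parisi-Zhang Equation at Fixed Coupling}
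\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent\textbf{Abstract.} For the stationary lattice KPZ equation, Sasamoto and Spohn bounded the variance of the two-point function between $t^{5/4}$ and $t^{3/2}$, in the sense of Laplace transforms. We prove that it is asymptotic to $t^{4/3}$ times the constant predicted by the KPZ scaling theory, for every nonzero coupling and every average slope. We also prove that the finite-dimensional distributions of the rescaled height converge to those of the stationary KPZ fixed point. The lattice dynamics does not preserve order and has no known exact solution. The proof compares its resolvent with that of the continuum equation.

\section{Introduction}

One-dimensional growth with local rules is believed to have a single large scale theory \cite{KPZ}. Heights fluctuate on the scale $t^{1/3}$ and correlations spread over distances $t^{2/3}$. The stationary two-point function of the slope should approach the scaling function $f_\KPZ$ of \cite{PS,FS,BFP}, and the rescaled height should approach the KPZ fixed point \cite{MQR,DOV}. These objects were obtained from exactly solvable models. For the continuum KPZ equation the exponents are proved in \cite{BQS} and the convergence to the fixed point in \cite{Vi,Wu}.

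Much less is known once the equation is put on a lattice. We consider the discretization introduced in \cite{KS} and studied by Sasamoto and Spohn \cite{SS},
\begin{equation}\label{model}
\begin{aligned}
du_j&=(w_j-w_{j-1})\,dt+\sqrt{D_0}\,(dB_j-dB_{j-1}),\qquad j\in\Z,\\
w_j&=\tfrac16\lambda_0(u_j^2+u_ju_{j+1}+u_{j+1}^2)+\nu_0(u_{j+1}-u_j).
\end{aligned}
\end{equation}
Here $\lambda_0\ne0$, $\nu_0,D_0>0$, and the $B_j$ are independent Brownian motions. Independent Gaussians of any mean $\rho$ and of variance $\chi=D_0/2\nu_0$ are invariant. In the stationary process set
\[
S(j,t)=\E\big(u_j(t)u_0(0)\big)-\rho^2,\qquad
\Var(t)=\chi^{-1}\sum_j(j+\lambda_0\rho t)^2S(j,t).
\]
For $\rho=0$ it is shown in \cite{SS}, by the resolvent method of \cite{LQSY}, that $\Var(t)$ lies between multiples of $t^{5/4}$ and $t^{3/2}$ in the sense of Laplace transforms. To our knowledge these bounds have not been improved. We will prove that
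\begin{equation}\label{main}
\lim_{t\to\infty}\frac{\Var(t)}{(2\lambda_0^2\chi t^2)^{2/3}}
=\la x^2\ra_\KPZ=\int x^2f_\KPZ(x)\,dx=0.5105\ldots,
\end{equation}
as predicted in \cite{SS}. We will also identify the continuum limit, whose existence is conjectured there, as the stationary KPZ fixed point.

If the coupling is sent to zero together with the lattice spacing, then \eqref{model} converges to the stochastic Burgers equation \cite{GP17,JM}. This does not determine the behavior at fixed coupling. KPZ exponents have been obtained by coupling arguments for the ASEP \cite{BS} and for a class of order preserving, non-integrable diffusions \cite{LNS}. Such arguments are not available here, since $\partial(w_j-w_{j-1})/\partial u_{j+1}$ has no sign. For finite range exclusion, Quastel and Valk\'o \cite{QV} found the order of the Laplace transformed variance by comparing resolvents with those of the TASEP. Quastel and Sarkar \cite{QS} proposed to obtain the scaling limit itself by comparing generators; see the corrigendum for the scope of their results.

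Closest to our method is the work of Gr\"afner, Gubinelli, and Perkowski \cite{GGP}, who compare continuum equations with two different viscosities. They use that the gradients of the forward and of the backward evolution have majorants of opposite monotonicity, to which a Gaussian correlation inequality applies. They credit this observation to an AI-generated note made public by Gubinelli. The same mechanism enters our Lemma \ref{size}. In our problem, however, only one of the two evolutions has such majorants, and the difference of the generators is not bounded by the Dirichlet form.

The argument runs as follows. Section \ref{s2} contains a Fock space estimate which reduces the effective size of the lattice field to a power of $\log\log t$. In Section \ref{s3} we bound the long time response of the continuum equation to a source of divergence form. In Section \ref{s4} the difference of the two generators is written in divergence form. Section \ref{s5} introduces a class of sources which have negligible long time response and which survives sufficiently many steps of perturbation theory. The limit \eqref{main} is Theorem \ref{T1} and the continuum limit is Theorem \ref{T2}. We take $\rho=0$ until Section \ref{s8}. All results concern the stationary process. The function $S(\cdot,t)$ is shown to converge weakly and in second moment, and we do not prove a local limit theorem for it.

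\section{The lattice KPZ equation}\label{s2}

Dividing $u$ by $\pm\sqrt\chi$ and multiplying time by $|\lambda_0|\sqrt\chi$, we may assume
\begin{equation}\label{units}
\lambda_0=\chi=1,\qquad D_0=2\nu_0 .
\end{equation}
Constants $c,C>0$ may depend on $\nu_0$. On the ring $\Z/n\Z$ the nonlinear drift conserves $\sum u_j^2$, so solutions are global. With $\nabla_j=\partial_j-\partial_{j+1}$ and adjoints taken in the Gaussian measure, the generator is
\[
\tilde L=-\nu_0H_0+\tilde A,\quad H_0=\sum_j\nabla_j^*\nabla_j,\quad
\tilde A=\tfrac16\sum_j(u_j^2+u_ju_{j+1}+u_{j+1}^2)\nabla_j=-\tilde A^* .
\]

To pass to $\Z$, run rings of sizes $n\le n'$ with the same data and noise on $|j|<n/2$, up to a time $t\le n^{1/2}$. By stationarity, the supremum of $|u_j|$ over a unit time interval has an exponential moment. Thus, outside an event of probability $Ce^{-cn^{1/4}}$, both solutions are bounded by $n^{1/4}$ on these sites. Iterating the integral equation $d$ times bounds their difference at distance $d+2$ from the boundary by $2n^{1/4}(Cn^{1/4}t)^d/d!$. Hence
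\begin{equation}\label{speed}
\|u_j^{(n)}(t)-u_j^{(n')}(t)\|_4\le Ce^{-cn^{1/4}},\qquad |j|\le n/4,\quad t\le n^{1/2}.
\end{equation}
The limit $n\to\infty$ is the stationary process on $\Z$. Comparison with a ring of size $|j|$ centered at $j$ gives $|S(j,t)|\le Ce^{-c|j|^{1/4}}$ for $|j|\ge t^2$, on $\Z$ and on every ring. For $|k|\le\pi$ define
\begin{equation}\label{dk}
d_k(t)=\frac2{k^2}\sum_j(1-\cos kj)S(j,t),\qquad d_0(t)=\Var(t).
\end{equation}
For nonzero $k\in2\pi\Z/n$ the ring version $d_k^{(n)}$ equals $k^{-2}\E|\hat u_k(t)-\hat u_k(0)|^2$, with $\hat u_k$ the normalized Fourier mode. It differs from $d_k$ by at most $Ce^{-cn^{1/4}}$ for $t\le n^{1/4}$. It follows that
\begin{equation}\label{dprop}
\big|d_k(t)^{1/2}-d_k(s)^{1/2}\big|\le d_k(|t-s|)^{1/2},\qquad
|d_k(t)-d_{k'}(t)|\le C(1+t)^8|k-k'| .
\end{equation}

We return to the ring. The mean $\bar u=n^{-1}\sum u_j$ is conserved. Let $a_k,a_k^*$ be the annihilation and creation operators of the nonzero modes, and put
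\[
\sigma_k=2|\sin(k/2)|,\qquad K=\sum_k\sigma_ka_k^*a_k .
\]
Then $H_0=\sum\sigma_k^2a_k^*a_k$ and $\tilde A=A_+-A_+^*+\bar u\tilde A_0$. Here $\tilde A_0=\frac12\sum(u_j+u_{j+1})\nabla_j$ is antisymmetric and commutes with every $a_k^*a_k$, while
\[
A_+=n^{-1/2}\sum_{p,q}v(p,q)\,a_p^*a_q^*a_{p+q},\qquad |v(p,q)|\le C\sigma_{p+q}.
\]
Let $\cS$ be the space of functions $g(u)$ with $\|(1+\bar u^2+K)^mg\|<\infty$ for all $m$. Polynomials are dense in $\cS$, and $u_j,\nabla_j,\nabla_j^*$ act continuously on it.

\begin{lemma}\label{fock}
Let $0<\zeta\le1$ and $g\in\cS\cap L^4$. Let $F=\zeta(\zeta-\tilde L)^{-1}g$ or $F=\zeta(\zeta-\tilde L^*)^{-1}g$, and set
\[
\cE^2=\|\nabla F\|^2+\zeta\|K^{3/2}g\|^2+n^{-4}\|g\|_4^2 .
\]
Then $F\in\cS$ and $\zeta\|K^{3/2}F\|^2\le C\cE^2$. For fixed $R$ and large $n$,
\begin{equation}\label{large}
\sum_{|i-j|\le R}\E\big[(1+u_i^6)(\nabla_jF)^2\big]\le C_R(\log\log n)^3\cE^2 .
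\end{equation}
\end{lemma}

\begin{proof}
Fix $\bar u$, and first restrict the resolvent equation to at most $N$ particles. Put $E_m=\la F,(1+K)^mH_0F\ra$. Testing the equation with $K^mF$ produces the term $\mathrm{Re}\la F,[K^m,A_+]F\ra$. A summand of $A_+$ raises $K$ by
\[
\sigma_p+\sigma_q-\sigma_{p+q}\in[0,2\min(\sigma_p,\sigma_q)].
\]
Let $\Phi$ be obtained from $(1+K)^{(m-1)/2}F$ by taking absolute values of the coefficients in the occupation number basis. In this basis $a_k$ and $a_k^*$ have nonnegative entries. So the commutator term is bounded by
\[
Cn^{-1/2}\sum_{\sigma_q\le\sigma_p}\sigma_q\sigma_{p+q}\la a_p\Phi,a_q^*a_{p+q}\Phi\ra\le CE_{m-1}^{1/2}\Sigma^{1/2},
\]
where
\[
\Sigma=\frac1n\sum_p\sigma_p^{-2}\Big\|\sum_{q:\,\sigma_q\le\sigma_p}\sigma_qa_q^*\,\sigma_{p+q}a_{p+q}\Phi\Big\|^2 .
\]
The commutation relations and the Schwarz inequality give, for any vectors $\Phi_q$,
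\[
\Big\|\sum_q\sigma_qa_q^*\Phi_q\Big\|^2\le\sum_q\sigma_q^2\|\Phi_q\|^2+\sum_{q,q'}\sigma_{q'}^2\|a_{q'}\Phi_q\|^2 .
\]
Use $k=p+q$ as summation variable. Since $n^{-1}\sum_{p:\sigma_p\ge\sigma_{q'}}\sigma_p^{-2}\le C/\sigma_{q'}$,
\[
\Sigma\le\sum_k\sigma_k^2\|a_k\Phi\|^2+C\sum_{k,q'}\sigma_k^2\sigma_{q'}\|a_{q'}a_k\Phi\|^2\le CE_m .
\]
Now $E_{m-1}\le E_m^{1-1/m}E_0^{1/m}$, and Young's inequality yields
\begin{equation}\label{Km}
\zeta\|K^{m/2}F\|^2+E_m\le C_m\big(E_0+\zeta\|K^{m/2}g\|^2\big)
\end{equation}
uniformly in $n,N,\bar u$. Also $\nu_0E_0\le\zeta\|g\|^2$. As $N\to\infty$, a subsequence of the truncated solutions therefore converges in every norm $\|(1+K)^m\cdot\|$. The limit is the resolvent, because polynomials belong to the domain of the closed generator. Integrating over $\bar u$ gives $F\in\cS$ and \eqref{Km} without truncation.

Let $r=\lceil\log^2n\rceil$ and let $v$ be the mean of $u$ over $[i,i+r)$. Write $u_i-v=a(\alpha)+a(\alpha)^*$. We have $\|\alpha\|\le1$ and $|\hat\alpha(k)|\le\min(2,r|k|)$, so that $n^{-1}\sum_{k\neq0}|\hat\alpha(k)|^2/\sigma_k\le C\log r$. Hence, for any vector $\Phi$,
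\[
\|(u_i-v)^3\Phi\|^2\le C\sum_{s=0}^3\|a(\alpha)^s\Phi\|^2\le C(\log r)^3\|(1+K)^{3/2}\Phi\|^2 .
\]
We take $\Phi=\nabla_jF$ and note that $\sum_j\|(1+K)^{3/2}\nabla_jF\|^2\le E_3$.

It remains to treat $v^6\le C+\vartheta(v)$, where $\vartheta\ge0$ is smooth, vanishes on $[-1,1]$, and equals $v^6$ for $|v|\ge2$. Suppose $F$ is defined with $\tilde L^*$, the other case being the same. Then $2\nu_0|\nabla F|^2=\tilde L^*(F^2)-2\zeta F(F-g)$ and $\|F\|_4\le\|g\|_4$. Thus
\[
\E\big[\vartheta(v)|\nabla F|^2\big]\le C\big(\|\tilde L\vartheta(v)\|+\|\vartheta(v)\|\big)\|g\|_4^2\le Ce^{-cr}\|g\|_4^2 ,
\]
since $v$ has variance $1/r$. Summing over $i$ proves \eqref{large}.
\end{proof}

\section{The continuum equation and its long time response}\label{s3}

Our reference dynamics is
\begin{equation}\label{kpz}
\partial_th=\nu\partial_x^2h+\tfrac12(\partial_xh)^2+\sqrt{2\nu}\,\xi .
\end{equation}
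Put $\beta=1/2\nu$, and let $Z_t(x,y)$ be the fundamental solution of $\partial_tZ=\nu\partial_y^2Z+\sqrt\beta Z\xi$. The Cole--Hopf solution and the density of the starting point of the polymer are
\[
e^{\beta h_t(y)}=\int_\R Z_t(x,y)e^{\beta h_0(x)}dx,\qquad \pi_t(x,y)=Z_t(x,y)e^{\beta h_0(x)-\beta h_t(y)} .
\]
In the variables $\beta h,\beta^3t,\beta^2x$ one has $\nu=1/2$. We call these standard units.

We use the following properties of $Z_t$, see \cite{AJRS,BG,MF}. It is continuous and positive, its mean is the heat kernel, and $Z_t(x',y)/Z_t(x,y)$ increases in $y$ when $x<x'$ (total positivity). Its law is invariant under translation, reflection, and exchange of $x$ and $y$, and is covariant under shear. In standard units the negative moments of $Z_t/\E Z_t$ are bounded for $t\le1$. Standard two-sided Brownian motion with any drift is invariant modulo constants.

For driftless Brownian $h_0$, let $X_t$ be sampled from $\pi_t(\cdot,0)$. Its annealed law is symmetric. By Gaussian integration by parts it is the two-point function of $\partial_xh$. We need two deeper results.

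\medskip\noindent
(A) \cite[Theorem 1.3]{BQS}. In standard units, $\E|X_t|^m\le C_mt^{2m/3}$ for $1<m<3$ and large $t$.

\smallskip\noindent
(B) \cite{Wu}. Fix continuous initial data of at most linear growth. As $\nu\to0$, the solution of \eqref{kpz} at time $t>0$, recentered by a constant, converges in law, locally uniformly in $x$, to the KPZ fixed point $\fh_t$ with these data.

\medskip\noindent
Our normalization is $\fh_t(x)=2^{-1/2}\fh^{\rm MQR}(\sqrt2\,t,x)$ in terms of \cite{MQR}. For Brownian data the two-point function of $\partial_x\fh$ is $(2t^2)^{-1/3}f_\KPZ((2t^2)^{-1/3}x)$ \cite{PS,BFP,MQR}. By (A) and (B), in standard units,
\begin{equation}\label{Xlim}
(2t^2)^{-1/3}X_t\ \Rightarrow\ f_\KPZ(x)\,dx\quad\text{as }t\to\infty,\text{ with uniformly integrable squares.}
\end{equation}

From now on $\tau$ is a large time scale and
\begin{equation}\label{par}
\zeta=z/\tau,\qquad n=\lceil\tau^{20}\rceil,\qquad \ell=\log\tau,\qquad \nu=(\log\ell)^{4/5}.
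\end{equation}
The number $z>0$ is fixed, constants may depend on it, and all estimates are for large $\tau$. We run \eqref{kpz} with $n$-periodic noise, and with $\eta=\partial_xh_0$ a white noise on $\T=\R/n\Z$, whose law is denoted by $\mu$. Thus a configuration is a continuous function $h$ on $\R$, modulo constants, with $h(x+n)-h(x)$ independent of $x$. The kernels $Z_t,\pi_t$ are still defined on $\R^2$. Total positivity and the translation, reflection, and shear symmetries persist, as one sees by mollifying the noise.

\begin{lemma}\label{ring}
On the line $\PP(|X_t|>w)\le Ce^{-c\sqrt w}$ for $w\ge C(\nu+t)^2$, uniformly in $\nu\ge1/2$. Couple ring and line so that data and noise agree on $[-n/2,n/2]$, and let $t\le\tau^2$, $|y|\le n/4$. Outside an event of probability $Ce^{-c\sqrt n}$, the two values of $h_t(y)$ differ by at most $e^{-n}$, and the two samples $X_t$ can be taken equal.
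\end{lemma}

\begin{proof}
Let $h_0(0)=0$. On the line, $\E e^{-\beta h_t(0)}\le C$ for $t\le1$, by Jensen's inequality and the negative moments. The time increments of $h_t(0)$ are stationary, so
\[
\PP(\beta h_t(0)<-w)\le C(1+t)e^{-w/(1+t)} .
\]
Moreover $\E\int_{|x|>w}Z_t(x,0)e^{\beta h_0(x)}dx\le Ce^{-2w}$ by the heat kernel bound. This proves the first claim.

Both fundamental solutions dominate the one killed on leaving $[-n/2,n/2]$, whose mean is the killed heat kernel. So the expected $L^1(dx)$ distance between the two versions of $Z_t(x,y)e^{\beta h_0(x)}$ is at most $e^{-n^{3/2}}$. On the line, the integral of this function exceeds $e^{-n}$ with probability at least $1-Ce^{-c\sqrt n}$. The second claim follows.
\end{proof}

In particular $\E X_t^2\le C(\nu^4+t^{4/3})$ on the line, by (A) and scaling. On the ring put $\varepsilon_t(w)=\sup_y\int_{|x-y|>w}\pi_t(x,y)dx$. Total positivity makes $\pi_t(\cdot,y)$ stochastically increasing in $y$, so a union bound over integer $y$ gives
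\begin{equation}\label{far}
\E\,\varepsilon_t(w)\le Cne^{-c\sqrt w},\qquad t\le\tau^2,\quad C(\nu+t)^2\le w\le n .
\end{equation}

A \emph{field} is a function $V(x,h)$, $x\in\T$. We write $(\cdot,\cdot)$ for the pairing in $L^2(\T)$, while $\la\cdot,\cdot\ra$ and $\|\cdot\|$ include the average over $\mu$. Let $D_x=\delta/\delta h(x)$, so that $D\eta(\psi)=-\psi'$, and let $H^1$ be the Sobolev space with norm $\|\phi\|+\|D\phi\|$. The semigroup $P_t$ and resolvent $R_\kappa$ on $L^2(\mu)$ have the formal generator
\[
L=-\nu D^*D+A,\qquad AF=\tfrac12\int_\T:\!\eta(x)^2\!:D_xF\,dx .
\]
The stationary Galerkin approximations converge in law to the Cole--Hopf solution. Their antisymmetric parts, applied to a polynomial cylinder function $F$ with $C^3$ test functions, converge to $AF$ in the dual of $H^1$ \cite{GP18,GP20}. The mean of $\eta$ only adds a translation. Taking weak limits gives the following. The adjoint $P_t^*$ is obtained from $P_t$ by $h\mapsto-h$. For square integrable $f$ and $U$, the function $\phi=R_\kappa(f+D^*U)$ lies in $H^1$, and
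\begin{align}
\kappa\|\phi\|^2+\nu\|D\phi\|^2&\le\la f,\phi\ra+\la U,D\phi\ra,\label{energy}\\
\kappa\la F,\phi\ra+\nu\la DF,D\phi\ra+\la AF,\phi\ra&=\la F,f\ra+\la DF,U\ra .\label{weak}
\end{align}
Here $R_\kappa D^*$ is the adjoint of $DR_\kappa^*$.

By Fourier expansion, $\E|\eta_t(\psi)-\eta_0(\psi)|^2\le\|\psi'\|_2^2\,\E\min(X_t^2,n^2)$. Let $f$ be a 1-Lipschitz function of $\eta(\psi)$, and let $G_\kappa=\kappa R_\kappa f$. Then \eqref{energy} and Lemma \ref{ring} give, for $\zeta\le\kappa\le\zeta^{1/2}$,
\begin{equation}\label{Gbound}
\kappa\|f-G_\kappa\|^2+\nu\|DG_\kappa\|^2\le\kappa\la f,f-G_\kappa\ra\le C\kappa^{-1/3}\|\psi'\|_2^2 .
\end{equation}
The same holds for $G_\kappa^*=\kappa R_\kappa^*f$.

The chain rule reads $DP_t=\cJ_tD$, where, with $\E_h$ the average over the noise given $h_0=h$,
\[
\cJ_tV(x,h)=\E_h\int_\R\pi_t(x,y)V(y,h_t)\,dy .
\]
Define $m_s=\cJ_s1$, which has mean one, and
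\[
m^\kappa=\int_0^\infty\Big(\frac\kappa{\pi t}\Big)^{1/2}e^{-\kappa t}\,\frac1t\int_0^tm_s\,ds\,dt,\qquad
M_\kappa(x,h)=\min\big(1,m^\kappa(x,-h)\big).
\]
The energy inequality gives $\kappa\|R_\kappa D^*V\|^2\le\|V\|^2$. The next two lemmas improve this by a weight which is small for most configurations.

\begin{lemma}\label{bismut}
For every square integrable field, $\kappa\|R_\kappa D^*V\|^2\le C\la V^2,M_\kappa\ra$.
\end{lemma}

\begin{proof}
We use the Bismut--Elworthy--Li argument \cite{EL}. Fix $h$ and a bounded function $v$ on $\T$, and put $j_s(y)=\int\pi_s(x,y)v(x)dx$. Both $e^{\beta h_s}$ and $j_se^{\beta h_s}$ solve the stochastic heat equation. Hence $e^{\beta h_s}(1+\epsilon\beta(1-s/t)j_s)$ solves it with the additional bounded adapted potential $-\epsilon\beta j_s/t+O(\epsilon^2)$. At $s=t$ this function equals $e^{\beta h_t}$. Remove the potential by Girsanov's theorem and differentiate at $\epsilon=0$. For smooth bounded cylinder functions $F$ this gives
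\[
(DP_tF,v)=\frac1{t\sqrt{2\nu}}\,\E_h\Big[F(h_t)\int_0^t\!\!\int_\T j_s(y)\,\xi(ds\,dy)\Big].
\]
By Jensen's inequality, $\E_h\|j_s\|_2^2\le(v^2,m_s)$. Apply the Schwarz inequality, reflect $h$, take $v=V(\cdot,h)$ for a bounded field $V$, and average over $\mu$. We obtain
\[
|\la DP_t^*F,V\ra|^2\le\frac{\|F\|^2}{2\nu t^2}\int_0^t\la V^2,m_s(\cdot,-h)\ra\,ds .
\]
Integration in $t$ yields $\kappa\|R_\kappa D^*V\|^2\le C\la V^2,m^\kappa(\cdot,-h)\ra$, and truncation removes the boundedness assumption. Use this for the part of $V$ on $\{m^\kappa(x,-h)\le1\}$, and \eqref{energy} for the rest.
\end{proof}

\begin{lemma}\label{decay}
There is $c_0\in(0,1)$ such that $\E M_\kappa(x)\le C\kappa^{c_0}$ for $\zeta\le\kappa\le1/\ell$.
\end{lemma}

\begin{proof}
We show that the initial height looks atypical from the starting point of the polymer. Work first on the line in standard units, with Brownian data $W$. For large $T$ let $k=\lfloor\frac1{40}\log_2T\rfloor$ and
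\[
N_i(W)=2^{-i}W(4^i),\qquad Y(W)=\sum_{k<i\le2k}N_i(W).
\]
The variance of $Y$ is at most $3k$. So for fixed $\delta>0$ the event $E=\{Y\le-\delta k/4\}$ has probability at most $CT^{-c}$. We claim that, for a suitable $\delta$,
\begin{equation}\label{seen}
\PP\big(W(X_s+\cdot)-W(X_s)\notin E\big)\le CT^{-c},\qquad T\le s\le T^3 .
\end{equation}

Put $b(x)=\log Z_s(x,0)$, which is independent of $W$. Let $\theta=s^{-1/10}$, and let $W'$ be another independent Brownian motion. Then
\[
\int Z_s(x,y)e^{W'(y)-\theta y}dy=e^{B(x)-\theta x},
\]
where $B$ has standard Brownian increments. Under the normalized integrand, the annealed law of $y$ is that of $x-\theta s+X_s$. By (A), with probability $1-O(s^{-7/15})$ the set $\{y\le0\}$ has weight at least $1/2$ at $x=\theta s/2$. By total positivity this then holds for all smaller $x$. Integrate the inequality $Z_s(x,y)Z_s(x',0)\ge Z_s(x,0)Z_s(x',y)$ over $y\le0$ with weight $e^{W'(y)-\theta y}$. This gives
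\[
b(x')-b(x)\ge B(x')-B(x)-\theta(x'-x)-\log2,\qquad x<x'\le\theta s/2 .
\]
The Gaussian vector $(2^{-i}(B(x+4^i)-B(x)))_{k<i\le2k}$ has covariance bounded by $3$. Its norm exceeds a large constant times $\sqrt k$ with probability at most $T^{-4}$. Take a union bound over integers $|x|\le s$, and bound the oscillations of $B$ on unit intervals by $\log T$. Use also $\theta4^i\le1$ and $\PP(|X_s|>s^{4/5})\le Cs^{-4/15}$. We find a constant $A_1$ such that, with probability $1-O(T^{-c})$,
\begin{equation}\label{reg}
b(X_s+4^i)-b(X_s)\ge-A_12^i\quad\text{for at least $k/2$ indices }i\in(k,2k].
\end{equation}

Let $\Delta_i$ be the increment of $W+b$ from $X_s$ to $X_s+4^i$. Since $X_s$ has density proportional to $e^{W+b}$, we have $\E e^{\Delta_i}=1$. Let $\E'$ denote expectation given $b$ and $X_s$. By Markov's inequality, $\E'\sum_i2^{-i}\Delta_i^+\le1$ with probability at least $1-2^{-k}$. Assume this and \eqref{reg}.

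The conditional law of $\hat W=W(X_s+\cdot)-W(X_s)$ is Wiener measure weighted by
\[
\Big(\int e^{\hat W(y)+b(X_s+y)}dy\Big)^{-1}.
\]
This weight is decreasing and log-concave in $\hat W$. Gaussian variables with nonnegative covariances are associated \cite{Pitt}. Hence each $N_i=N_i(\hat W)$ is stochastically dominated by a standard Gaussian $N$, and $\E'N_i\le0$. For the indices in \eqref{reg} we also have $N_i\le\min(N_i,A_1)+2^{-i}\Delta_i^+$. With $\delta=\E(N-A_1)^+$ it follows that $\E'Y\le1-\delta k/2$. By Pr\'ekopa's theorem the conditional law of $Y$ is a log-concave perturbation of a Gaussian of variance at most $3k$. So it satisfies $\PP'(Y-\E'Y>r)\le e^{-r^2/6k}$, see \cite{BGL}. This proves \eqref{seen}.

Return to the original units and take $T=\kappa^{-1/2}$. For $s\in[\kappa^{-2/3},\kappa^{-3/2}]$ we have $\beta^3s\in[T,T^3]$, and Lemma \ref{ring} transfers \eqref{seen} to the ring. By translation invariance it then says that $\E[m_s(0)1_{E^c}]\le C\kappa^c$. The other values of $s$ have total weight at most $C\kappa^{1/6}$ in $m^\kappa$. Therefore
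\[
\E M_\kappa(0)\le\mu(E)+\E[m^\kappa(0)1_{E^c}]\le C\kappa^{c_0}.\qedhere
\]
\end{proof}

\section{Relation between the two generators}\label{s4}

Let $\varphi\in C^3_c$ be a Daubechies scaling function \cite{Dau}. Its translates $\varphi_j$ are orthonormal, $\sum\varphi_j=1$, and $\sum j\varphi_j(x)=x+\mathrm{const}$. Together with the wavelets $e_\alpha$ of scales $2^{-l}$, $l\ge0$, they form an orthonormal basis of $L^2(\T)$. We realize the lattice field as
\[
u_j=\eta(\varphi_j),
\]
and denote by $\Pi$ the projection onto the span of the $\varphi_j$. Let $\mathsf r_j$ be the compactly supported primitive of $\varphi_j-\varphi_{j+1}$. Let $\mathsf s_j=-\sum_{i\le j}\varphi_i'$, which also has compact support. Both are defined on $\R$ and then periodized. For any $\phi\in H^1$ and any smooth function $F$ of $u$ alone,
\begin{equation}\label{grad}
\nabla_j\phi=(D\phi,\mathsf r_j),\qquad DF=\sum_j\mathsf s_j\nabla_jF .
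\end{equation}
We write $(\sff\otimes\sg)V=(\sg,V)\sff$.

\begin{lemma}\label{stream}
There is an antisymmetric operator
\[
\Psi=\sum_m\eta(\gamma_m)(\sff_m\otimes\sg_m-\sg_m\otimes\sff_m)
\]
such that $\la(A-\tilde A)F,\phi\ra=\la\Psi DF,D\phi\ra$ for polynomials $F(u)$ and $\phi\in H^1$. Each index $m$ has a level $l\ge0$, and there are at most $C2^l$ indices of level $l$ per unit length. The deterministic functions $\gamma_m,\sff_m,\sg_m$ are supported in a common interval of bounded length and have $C^2$ norms at most $C2^{3l}$. Moreover,
\begin{equation}\label{level}
\|\gamma_m\|_2\le C,\qquad\sum_{m\text{ of level }l}|\sff_m(x)\sg_m(y)|\le C2^{-l/2}.
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $\phi$ to be a polynomial in the basis coordinates. Expand $AF=\frac12\sum_j\nabla_jF\int\mathsf s_j:\!\eta^2\!:$ in the basis. The terms containing a wavelet add up to
\[
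\sum_{\alpha,j}:\!\eta(e_\alpha)\eta(\gamma_{\alpha j})\!:\nabla_jF,\qquad\gamma_{\alpha j}=\tfrac12(1+\Pi)(\mathsf s_je_\alpha).
\]
Let $\partial_\alpha$ be the derivative in the coordinate $\eta(e_\alpha)$. Since $\partial_\alpha F=0$, integration by parts turns the pairing of one term with $\phi$ into
\[
\E\big[\eta(\gamma_{\alpha j})(\nabla_jF\,\partial_\alpha\phi-\partial_\alpha F\,\nabla_j\phi)\big].
\]
Now $\partial_\alpha\phi$ is the pairing of $D\phi$ with the primitive of $e_\alpha$. At level $l$ these primitives are $O(2^{-l/2})$ and their supports have bounded overlap. So these terms have the required form.

The remaining part of $AF$ is $A^\Pi F=\sum_j(\varphi_j,\Pi\eta\,(\Pi\eta)')\partial_jF$. The Wick constant drops out because $\sum_j\nabla_j=0$. Identify a sequence $a$ with the function $\sum a_j\varphi_j$, and consider
\[
\mathsf t(a,b,c)=\tfrac13\int a(bc'-b'c),\qquad
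\tilde{\mathsf t}(a,b,c)=\tfrac16\sum_j(a_j+a_{j+1})(b_jc_{j+1}-b_{j+1}c_j).
\]
Integration by parts gives
\[
\la A^\Pi F,\phi\ra=\E\,\mathsf t(u,\partial F,\partial\phi),\qquad
\la\tilde AF,\phi\ra=\E\,\tilde{\mathsf t}(u,\partial F,\partial\phi).
\]
Indeed, the second derivatives of $F$ cancel by antisymmetry in $b,c$. The contraction of the first and third arguments vanishes by translation invariance, since both forms vanish at $(a,1,a)$. The same computation gives zero for any totally antisymmetric form.

A translation invariant form $\sum t_{jk}a_ib_{i+j}c_{i+k}$ of finite range has as its symbol the Laurent polynomial $\sum t_{jk}z_2^jz_3^k$. With $z_1=(z_2z_3)^{-1}$, permuting the arguments permutes the $z_i$. At $z_2=1$, $z_3=s$, the symbol of $\tilde{\mathsf t}-\mathsf t$ is
\[
e(s)=\tfrac16(s-s^{-1})-\tfrac13\sum_j(\varphi_0,\varphi_j')s^j .
\]
We have $e(1/s)=-e(s)$, and $e'(1)=0$ because $\sum j\varphi_j'=1$. Thus
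\begin{equation}\label{ediv}
e(s)=(s-s^{-1})(s+s^{-1}-2)P(s+s^{-1})
\end{equation}
for a polynomial $P$. Subtract from $\tilde{\mathsf t}-\mathsf t$ the totally antisymmetric form with symbol
\[
(z_1-z_2)(z_2-z_3)(z_3-z_1)P(z_1+z_2+z_3-1).
\]
The resulting symbol vanishes at $z_2=1$ and is antisymmetric in $z_2,z_3$. It is therefore $(1-z_2)(1-z_3)$ times an antisymmetric Laurent polynomial. Hence $\la(A^\Pi-\tilde A)F,\phi\ra$ is a sum of local terms $\E[\eta(\gamma_{ij})(\nabla_iF\nabla_j\phi-\nabla_jF\nabla_i\phi)]$. We assign them level $0$.
\end{proof}

Let $\Psi_\nu$ be obtained from $\Psi$ by keeping only the levels with $2^l\le\nu^4$ and replacing $\eta(\gamma_m)$ by $\nu\sin(\eta(\gamma_m)/\nu)$. The sine is used because it is both bounded and entire. Given $u$, the variable $\eta(\gamma_m)$ is Gaussian with bounded variance, and its mean is controlled by the nearby $|u_i|$. From $|r-\nu\sin(r/\nu)|\le|r|^3/\nu^2$, \eqref{level}, and Minkowski's inequality we get
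\begin{equation}\label{trunc}
\|(\Psi-\Psi_\nu)DF\|^2\le C\nu^{-4}\sum_{|i-j|\le C}\E\big[(1+u_i^6)(\nabla_jF)^2\big].
\end{equation}

With $\Gamma=\sum_j\mathsf s_j\otimes\mathsf r_j$, define the $h$-dependent operators
\[
\sa=\nu_0\sum_j\mathsf r_j\otimes\mathsf r_j+\nu(1-\Gamma)^*(1-\Gamma)+\Psi_\nu,\qquad\sbb=1-\sa/\nu
\]
on $L^2(\T)$. Since $\|\Gamma V\|_2^2\le C\sum(\mathsf r_j,V)^2$, we have, for every $h$,
\begin{equation}\label{ell}
(V,\sa V)\ge c\|V\|_2^2,\qquad\|\sa\|\le C\nu .
\end{equation}
By \eqref{grad}, $(1-\Gamma)DF=0$ for polynomials $F(u)$. So Lemma \ref{stream} becomes
\begin{equation}\label{match}
\la DF,\sa D\phi\ra+\la AF,\phi\ra=-\la\tilde L^*F,\phi\ra+\la(\Psi-\Psi_\nu)DF,D\phi\ra .
\end{equation}
The identity operator cancels in $\sbb$. After relabeling,
\begin{equation}\label{bform}
\sbb=\sum_ic_i(h)\,\sff_i\otimes\sg_i ,
\end{equation}
where $c_i$ is either $1$ or $\sin(\eta(\gamma_i)/\nu)$. There are at most $\nu^C$ terms per unit length. The functions $\sff_i,\sg_i,\gamma_i$ have $C^2$ norms at most $\nu^C$ and are supported in an interval $I_i$ of length $R$, a fixed integer.

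\section{Monotone majorants}\label{s5}

Let $\cM$ be the cone of nonnegative fields such that
\[
q(x,h+\psi)\le e^{\beta\psi(x)}q(x,h)\qquad\text{for }0\le\psi\in C(\T).
\]
It contains the nonnegative deterministic fields. It is preserved by $\cJ_t$, because $h_t$ is increasing in $h$ and
\[
e^{-\beta h(x)}\cJ_tq(x,h)=\E_h\int Z_t(x,y)\,e^{-\beta h_t(y)}q(y,h_t)\,dy .
\]

Given the mean slope of $h$, the function $h(\cdot)-h(x)$ on $[x,x+n]$ is a Brownian bridge plus a linear function, and its covariances are nonnegative. For $q\in\cM$, $q(x,h)$ is a decreasing function of the bridge, continuous in the uniform norm. Since $m_s\in\cM$, the weight $M_\kappa(x,h)$ is an increasing function of it. Furthermore $M_\kappa$ does not depend on the mean slope, since a shear only shifts the variable $y$ which is integrated out in $m_s$. Thus \cite{Pitt} and Lemma \ref{decay} imply
\begin{equation}\label{fkg}
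\la q^2,M_\kappa\ra\le C\kappa^{c_0}\|q\|^2,\qquad q\in\cM,\quad\zeta\le\kappa\le1/\ell .
\end{equation}

We must allow for small exceptional sets. Put
\[
|q|_1=\int_\T q,\qquad\sN q(x)=\int_{|y-x|\le R}q(y)dy,\qquad[h]=\sup_{|x-y|\le1}|h(x)-h(y)| .
\]
A field $\fq\ge0$ has \emph{size} $(B,p)$ if $\fq\le q+r$ with $q\in\cM$, $r\ge0$, and
\[
\|\sN q\|\le B,\qquad\big\||q|_1\big\|_{L^p(\mu)}\le nB,\qquad\big\||r|_1\big\|_{L^p(\mu)}\le Be^{-\ell^{5/4}}.
\]

\begin{lemma}\label{size}
Let $e^{\ell^{3/4}}\le B\le\tau$ and $4\le p\le\ell^{1/20}$, and let $\fq$ have size $(B,2p)$. Then

(i) $\ell(1+[h])\fq$ and $\fq+\sN\fq$ have size $(B^2,p)$;

(ii) $\la(\sN\fq)^2,M_\kappa\ra\le B^4\kappa^{c_0}$ for $\zeta\le\kappa\le1/\ell$;

(iii) $\int_0^\infty e^{-\kappa t}\cJ_t\fq\,dt$ has size $(B^8,p)$ for $\kappa\ge1/B$.
\end{lemma}

\begin{proof}
Let $\mathcal G=\{[h]\le\ell^{2/3}\}$. From $\mu([h]>s)\le Cne^{-cs^2}$ and $\frac43-\frac1{20}>\frac54$ we get
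\begin{equation}\label{bad}
\|1_{\mathcal G^c}e^{R[h]}\|_{2p}\le n^{-3}e^{-\ell^{5/4}}.
\end{equation}
For the first field in (i), use $\ell(1+\ell^{2/3})q$ as the monotone part, and estimate the rest by \eqref{bad} and H\"older's inequality. For the second, put
\[
q'(x)=e^{R\ell^{2/3}}\int_{|y-x|\le R}e^{\beta h(x)-\beta h(y)}q(y)\,dy,\qquad r'=\sN r+1_{\mathcal G^c}\sN q .
\]
Then $q'\in\cM$, $\sN\fq\le q'+r'$, and $q'\le e^{R\ell^{2/3}+R[h]}\sN q$. Using \eqref{bad} we obtain
\[
\|q'\|\le B^{3/2},\quad\big\||q'|_1\big\|_p\le nB^{3/2},\quad\big\||r'|_1\big\|_p\le CBe^{-\ell^{5/4}},\quad\|r'\|\le\tau^{-1}.
\]
This proves (i), and with \eqref{fkg} it proves (ii).

For (iii) note that $|\cJ_tq|_1=P_t|q|_1$, and likewise for $r$. So $\cJ_t$ does not increase the $L^p$ norms of the masses. The times $t>B\ell^2$ can therefore be put into the remainder. For $t\le B\ell^2$ take $w=B^5$. Since $\int\pi_t(x,y)dx=1$,
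\[
\sN\cJ_tq(x)\le\E_h\Big[\int_{|y-x|\le w+R}q(y,h_t)\,dy+\varepsilon_t(w)\,|q|_1(h_t)\Big].
\]
By stationarity and \eqref{far}, $\|\sN\cJ_tq\|\le CwB+1$. Integrate over $t$.
\end{proof}

The operator $D^*$ costs a derivative, so we work with holomorphic functions. The \emph{ball of radius $\delta$} around $h$ consists of the $h+\psi$ with $\psi\in C(\T;\mathbb C)$ and $\|\psi\|_\infty<\delta$. A field $V$ has \emph{majorant $\fq$ with radius $\delta$} if, for almost every $h$, it extends holomorphically to this ball with values in $L^1(\T)$, and throughout the ball
\begin{equation}\label{maj}
|V|\le\fq(\cdot,h),\qquad|D(V,v)|\le\|v\|_\infty\,\fq(\cdot,h)\quad\text{for }v\in C(\T;\mathbb C).
\end{equation}
We use two rules. Suppose that $\phi\in L^2(\mu)$ is holomorphic on the balls of radius $\delta\le1$ and that $|D\phi|\le\fq$ there, with $|\fq|_1\in L^2(\mu)$.

\medskip\noindent
(R1) The field $D\phi$ has majorant $\fq/\delta'$ with radius $\delta-\delta'$. This is Cauchy's estimate, since $D(D\phi,v)$ is the derivative of $D\phi$ in the direction $v$.

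\smallskip\noindent
(R2) The function $P_t\phi$ is holomorphic on the same balls, and $|DP_t\phi|\le e^2\cJ_t\fq$ there. Indeed, the perturbation $\psi$ evolves into $\psi_t$ given by $e^{\beta\psi_t(y)}=\int\pi_t(x,y)e^{\beta\psi(x)}dx$. The exponential maps discs of radius at most one bijectively onto convex sets, so $\|\psi_t\|_\infty<\delta$. The perturbed kernel is $\pi_t(x,y)e^{\beta\psi(x)-\beta\psi_t(y)}$, and the chain rule applies.

\medskip\noindent
These pointwise derivatives agree with the Sobolev derivatives, by the Cameron--Martin formula and dominated convergence.

Let $J=\lceil\nu^{9/8}\rceil$, $C_0=60/c_0$, and $B_j=\exp(C_0^j\ell^{3/4})$. Because $J=o(\log\ell)$,
\begin{equation}\label{room}
8^J=\ell^{o(1)},\qquad e^{C\nu}=\ell^{o(1)},\qquad B_J=\tau^{o(1)} .
\end{equation}
A field is of \emph{class} $j\le J$ if it has a majorant of size $(B_j,8^{J+1-j})$ with radius $1-j/2J$. The classes increase with $j$. A linear combination of two fields of class $j$, with coefficients at most $\ell$, is of class $j+1$.

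\begin{lemma}\label{class}
Let $V$ be of class $j<J$. Then $\sbb V$ is of class $j+1$, and
\begin{equation}\label{quiet}
\kappa\|R_\kappa D^*\sbb V\|^2\le B_j^5\kappa^{c_0},\qquad\zeta\le\kappa\le1/\ell .
\end{equation}
Moreover, $DR_\zeta D^*\sbb V$ is within distance $1/\ell$, in $\|\cdot\|$, of a field of class $j+1$.
\end{lemma}

\begin{proof}
Let $\fq$ be the majorant. Write $\lesssim$ for inequality up to a factor $e^{C\nu}$. By \eqref{bform}, $\sbb V=\sum v_i\sff_i$ with $v_i=c_i(\sg_i,V)$. On the ball, $|c_i|\lesssim1$ and $|Dc_i|\lesssim1_{I_i}$. Apply \eqref{maj} with $v=\sum\epsilon_ic_i\sg_i$, the coefficients being frozen. For arbitrary numbers $|\epsilon_i|\le1$ this gives
\begin{equation}\label{vi}
\sum_{i:\,x\in I_i}|v_i|\lesssim\sN\fq(x),\qquad\Big|D\sum_i\epsilon_iv_i\Big|\lesssim\fq+\sN\fq .
\end{equation}
So $\sbb V$ has majorant $\ell(\fq+\sN\fq)$, and it is of class $j+1$ by Lemma \ref{size}(i). Also $|\sbb V|\le\ell\,\sN\fq$, and \eqref{quiet} follows from Lemmas \ref{bismut} and \ref{size}(ii).

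Next,
\[
D^*\sbb V=\sum_iv_i\,\eta(\sff_i')-\sum_i(\sff_i,Dv_i).
\]
The gradient of the first sum is $\sum\eta(\sff_i')Dv_i-\sum v_i\sff_i''$. To it we apply \eqref{vi} and $|\eta(\sff_i')|\lesssim1+[h]$. The second sum is the average of $(\sum\epsilon_i\sff_i,D\sum\epsilon_iv_i)$ over independent signs $\epsilon_i$, and $\|\sum\epsilon_i\sff_i\|_\infty\lesssim1$. To it we apply \eqref{vi} and (R1) with $\delta'=1/4J$. Thus $D^*\sbb V\in L^2(\mu)$ and, on the smaller ball,
\[
|DD^*\sbb V|\lesssim(1+[h])(\fq+\sN\fq).
\]
By (R2) and a second use of (R1), the field $DR_\kappa D^*\sbb V$ has the majorant
\[
\int_0^\infty e^{-\kappa t}\cJ_t\big[\ell(1+[h])(\fq+\sN\fq)\big]dt
\]
with radius $1-(j+1)/2J$. Choose $\kappa\in2^{\mathbb N}\zeta$ between $B_j^{-7/c_0}$ and twice this value, which is possible by \eqref{room}. Apply Lemma \ref{size}(i) twice, and then (iii) with $B=B_j^{7/c_0}$. This shows that $DR_\kappa D^*\sbb V$ is of class $j+1$.

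Finally, $R_{\kappa'}-R_{2\kappa'}=\kappa'R_{2\kappa'}R_{\kappa'}$. So \eqref{energy} and \eqref{quiet} give
\[
\|D(R_{\kappa'}-R_{2\kappa'})D^*\sbb V\|^2\le\kappa'\|R_{\kappa'}D^*\sbb V\|^2\le B_j^5(\kappa')^{c_0}.
\]
Sum the norms over $\kappa'=\zeta,2\zeta,\ldots,\kappa/2$. The result is $\|D(R_\zeta-R_\kappa)D^*\sbb V\|\le C/B_j\le1/\ell$.
\end{proof}

Call $f$ \emph{admissible} if $f=\eta(\psi)$ with $\psi\in H^1(\T)$, or if $f$ is $\cos\eta(\psi)$ or $\sin\eta(\psi)$ and in addition $\|\psi'\|_1\le1$. For such $f$ set
\[
Q=\zeta^{-1/6}\|\psi'\|_2,\qquad G=\zeta R_\zeta f .
\]

\begin{lemma}\label{start}
If $f$ is admissible and $Q>0$, then $DG/Q$ is of class $1$.
\end{lemma}

\begin{proof}
On balls of radius one, $|Df|/Q\le\theta:=2|\psi'|/Q$. Put $q_\theta=\zeta\int e^{-\zeta t}\cJ_t\theta\,dt$. This field lies in $\cM$ and has mass $\|\theta\|_1\le n$. By (R2) and (R1) it suffices to show that $\|\sN q_\theta\|\le C$.

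Splitting $\theta$ into four parts, we may assume that it is supported in an interval of length $n/4$. Let $I$ be the concentric interval of length $n/2$, and let $\bar\theta=\theta(\cdot-n/2)$. Since $\theta-\bar\theta$ has mean zero, it equals $D\bar f$ for a linear observable $\bar f$. By \eqref{Gbound},
\[
\|q_\theta-q_{\bar\theta}\|=\|\zeta DR_\zeta\bar f\|\le C\zeta^{-1/6}\|\theta\|_2\le C .
\]
Now $q_\theta\le|q_\theta-q_{\bar\theta}|+1_Iq_{\bar\theta}+1_{I^c}q_\theta$. The masses of the last two terms have $L^2(\mu)$ norm at most $Ce^{-c\tau}$. This follows from \eqref{far} with $w=n/8$ for $t\le\tau^2$, and from the factor $e^{-\zeta t}$ for larger $t$.
\end{proof}

\section{Variance of the two-point function}\label{s6}

We now correct $G$ to an approximate solution of the lattice resolvent equation.

\begin{proposition}\label{compare}
For every admissible $f$ there is $\phi\in H^1$ such that
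\begin{equation}\label{close}
\zeta^{1/2}\|\phi-G\|\le o(1)\,Q,\qquad\zeta|\la f,\phi-G\ra|\le o(1)\,Q^2 .
\end{equation}
Moreover, for all $g\in\cS\cap L^4$, with $F=\zeta(\zeta-\tilde L^*)^{-1}g$ and $\cE$ as in Lemma \ref{fock},
\begin{equation}\label{dual}
\zeta|\la F,f\ra-\la g,\phi\ra|\le o(1)\,Q\,\cE .
\end{equation}
Here $o(1)\to0$ as $\tau\to\infty$, uniformly in $f$ and $g$.
\end{proposition}

\begin{proof}
If $Q=0$, then $f$ is conserved by both dynamics and we take $\phi=f$. Otherwise we divide $f$ by $Q$, and so assume $Q=1$. We seek $\phi=G+R_\zeta D^*U$ with $U=(\nu-\sa)D\phi$. Introduce the Cayley transforms
\[
\mathsf C=2\nu DR_\zeta D^*-1,\qquad\mathsf k=(\nu-\sa)(\nu+\sa)^{-1}=\sbb(2-\sbb)^{-1}.
\]
By \eqref{energy}, $\|\mathsf C\|\le1$. By \eqref{ell},
\[
\|(\nu+\sa)V\|^2-\|(\nu-\sa)V\|^2=4\nu\la V,\sa V\ra\ge\frac c\nu\|(\nu+\sa)V\|^2,
\]
so $\|\mathsf k\|\le1-c/\nu$. Hence the equation
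\begin{equation}\label{fix}
U=\mathsf k(\mathsf CU+2\nu DG)
\end{equation}
has a unique solution, and $\|U\|\le C\nu^2$ by \eqref{Gbound}. For $\phi=G+R_\zeta D^*U$ it reads $U=\mathsf k(2\nu D\phi-U)$, which is equivalent to $U=(\nu-\sa)D\phi$.

We approximate $U$ within our classes. The operator $2-\sbb$ has bounded norm and symmetric part at least one. Thus $\|1-\gamma(2-\sbb)\|\le1-\gamma/2$ for a small constant $\gamma$. Consequently
\[
\mathsf k_d=\gamma\sbb\sum_{i<d}(1-\gamma(2-\sbb))^i
\]
satisfies $\|\mathsf k-\mathsf k_d\|\le\nu^{-20}$ for some $d=O(\log\nu)$.

Iterate \eqref{fix} from $U_0=0$ with two changes. Replace $\mathsf k$ by $\mathsf k_d$, and replace $DR_\zeta D^*U_i$ by the approximation from Lemma \ref{class}. By Lemmas \ref{class} and \ref{start}, each $U_i$ has the form $\sbb V_i$, and one step raises the class of $V_i$ by $O(d)$. The errors satisfy
\[
\|U_{i+1}-U\|\le(1-c/\nu)\|U_i-U\|+C\nu^{-18}.
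\]
After $O(\nu\log\nu)$ steps, $\|U_i-U\|\le C\nu^{-17}$. The class reached is $O(\nu\log^2\nu)$, which is less than $J$. Apply \eqref{quiet} and \eqref{room} to $U_i$, and \eqref{energy} to $U-U_i$. We obtain
\begin{equation}\label{Uquiet}
\kappa^{1/2}\|R_\kappa D^*U\|\le C\nu^{-17},\qquad\zeta\le\kappa\le\zeta^{1/2}.
\end{equation}
For $\kappa=\zeta$ this is the first bound in \eqref{close}.

For the second, take $\kappa=\nu^{18}\zeta$ and use $G_\zeta^*=G_\kappa^*+(\kappa-\zeta)R_\kappa^*(G_\zeta^*-f)$. By \eqref{Gbound} and \eqref{Uquiet},
\begin{align*}
\zeta|\la f,\phi-G\ra|=|\la DG_\zeta^*,U\ra|
&\le\|DG_\kappa^*\|\,\|U\|+\kappa\|G_\zeta^*-f\|\,\|R_\kappa D^*U\|\\
&\le C\nu^{-1}+C\nu^{-8}.
\end{align*}

Insert $U=(\nu-\sa)D\phi$ in \eqref{energy}. By \eqref{ell}, \eqref{Gbound}, and the bound just proved,
\[
c\|D\phi\|^2\le\zeta\la f-\phi,\phi\ra\le\zeta\la f-\phi,f\ra\le C .
\]
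No power of $\nu$ is lost here. Next insert $U$ in \eqref{weak} and use \eqref{match}. This gives
\[
\la(\zeta-\tilde L^*)F,\phi\ra+\la(\Psi-\Psi_\nu)DF,D\phi\ra=\zeta\la F,f\ra ,
\]
first for polynomials $F(u)$ and then, by continuity, for $F\in\cS$. By \eqref{trunc} and \eqref{large}, the left side of \eqref{dual} is at most
\[
C\nu^{-2}(\log\ell)^{3/2}\cE=C(\log\ell)^{-1/10}\cE .\qedhere
\]
\end{proof}

The exponent $4/5$ in \eqref{par} meets two requirements. The last step needs an exponent larger than $3/4$, while \eqref{room} needs one smaller than $1$.

\begin{theorem}\label{T1}
For all $\lambda_0\ne0$, $\nu_0,D_0>0$, and $\rho\in\R$,
\[
\Var(t)=\big(\la x^2\ra_\KPZ+o(1)\big)(2\lambda_0^2\chi t^2)^{2/3}\qquad\text{as }t\to\infty .
\]
\end{theorem}

For $\rho=0$, in the notation of \cite{SS} and through the Green--Kubo formula of Section 4 there, this says that
\[
\la\hat g^0,(\zeta+H)^{-1}\hat g^0\ra^0\sim3^{-2/3}\,\Gamma(7/3)\,\la x^2\ra_\KPZ\,(\lambda^2\zeta)^{-1/3}\qquad\text{as }\zeta\to0 .
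\]
It replaces the bounds of order $\zeta^{-1/4}$ and $\zeta^{-1/2}$ in \cite[Theorem 5.1]{SS}.

\begin{proof}[Proof for $\rho=0$]
Let $k\in2\pi\Z/n$ with $0<k\le\tau^{-1/2}$, and let $\psi(x)=(2/n)^{1/2}\cos kx$. Take $f=\eta(\psi)$ and $g=\eta(\Pi\psi)$. Then $Q=k\zeta^{-1/6}$, the function $g$ is a real lattice Fourier mode, and $\|g-f\|\le Ck$. Put
\begin{align*}
\tilde\Delta&=\la g-F,f\ra=\la g-F,g\ra=\tfrac12k^2\|g\|^2\,\zeta\int_0^\infty e^{-\zeta t}d_k^{(n)}(t)\,dt,\\
\Delta&=\la g,f-G\ra=\|g\|^2\,\zeta\int_0^\infty e^{-\zeta t}\,\E(1-\cos kX_t)\,dt .
\end{align*}
We have $\zeta\Delta\le CQ^2$ and $\nu_0\|\nabla F\|^2=\zeta\la g-F,F\ra\le\zeta\tilde\Delta$. Also $\|K^{3/2}g\|\le k^{3/2}$. Thus $\cE^2\le C(\zeta\tilde\Delta+Q^2)$. The two bounds in \eqref{close} give $\zeta\la g,\phi-G\ra=o(Q^2)$. Hence \eqref{dual} implies
\[
\zeta|\tilde\Delta-\Delta|\le o(1)(\zeta\tilde\Delta+Q^2),
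\]
and therefore $\zeta|\tilde\Delta-\Delta|=o(Q^2)$. By \eqref{speed} and Lemma \ref{ring} we may pass to infinite volume on both sides, the times $t>\tau^2$ being negligible. We arrive at
\begin{equation}\label{laplace}
\zeta\int_0^\infty e^{-\zeta t}\Big(d_k(t)-\frac2{k^2}\E(1-\cos kX_t)\Big)dt=o(\tau^{4/3}),
\end{equation}
uniformly in the stated range of $k$.

For $|k|>\tau^{-1/2}$ one has trivially $d_k\le4\tau$. Together with \eqref{laplace} for $z=1$ and the Lipschitz bound in \eqref{dprop}, this gives $\int_0^\tau d_k(t)dt\le C\tau^{7/3}$ for all $|k|\le\pi$ and large $\tau$. Averaging $d_k(t)\le2d_k(s)+2d_k(s+t)$ over $s$ yields
\begin{equation}\label{dbound}
d_k(t)\le C(1+t)^{4/3},\qquad|k|\le\pi,\quad t\ge0 .
\end{equation}

By \eqref{dprop} and \eqref{dbound}, the functions $t\mapsto\tau^{-4/3}\Var(\tau t)$ are bounded by $C(1+t)^{4/3}$ and are asymptotically equicontinuous on compact intervals. Take $k=2\pi/n$ in \eqref{laplace}, and replace $d_k$ by $d_0$ using \eqref{dprop}. Since $\beta^3\tau\to\infty$, \eqref{Xlim} shows that the Laplace transforms of these functions converge, for each $z>0$, to that of $\la x^2\ra_\KPZ(2t^2)^{2/3}$. Every subsequential limit therefore equals this function. Set $t=1$ and undo the normalization \eqref{units}.
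\end{proof}

\section{Continuum limit}\label{s7}

We keep the units \eqref{units}. Define lattice heights by
\[
\mathsf h_j-\mathsf h_{j-1}=u_j,\qquad\mathsf h_0(0)=0,\qquad d\mathsf h_j=w_j\,dt+\sqrt{D_0}\,dB_j .
\]
Their mean is $\rho j+(\frac13+\frac12\rho^2)t$.

\begin{theorem}\label{T2}
Let $\nu_0>0$ and $\rho\in\R$. As $\tau\to\infty$, the field
\[
\tau^{-1/3}\big(\mathsf h_j(\tau t)-\E\,\mathsf h_j(\tau t)\big),\qquad j=\lfloor\tau^{2/3}x-\rho\tau t\rfloor,
\]
indexed by $t\ge0$ and $x\in\R$, converges in finite-dimensional distributions to the KPZ fixed point $\fh_t(x)$ started from a standard two-sided Brownian motion. For every Schwartz function $\psi$,
\begin{equation}\label{Slim}
\lim_{t\to\infty}\sum_j\psi\Big(\frac{j+\rho t}{(2t^2)^{1/3}}\Big)S(j,t)=\int\psi(x)f_\KPZ(x)\,dx .
\end{equation}
\end{theorem}

\begin{proof}[Proof for $\rho=0$]
Let $\epsilon=\tau^{-2/3}$. Take a white noise $\omega$ on $\R$, and set $\eta(x)=\epsilon^{1/2}\omega(\epsilon x)$ on $[-n/2,n/2)$. All our functions then belong to the fixed space $L^2(\omega)$. For $\psi\in C_c^\infty(\R)$, the identity $\sum\varphi_j=1$ gives
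\[
\epsilon^{1/2}\sum_j\psi(\epsilon j)u_j\to\omega(\psi)\quad\text{in }L^2 .
\]
So the conditional expectation $E_\tau$ given $u$ tends strongly to the identity. Let $T_t^\tau=e^{\tau t\tilde L}E_\tau$, and let $T_t$ be the semigroup of $\partial_x\fh$. We claim that $T_t^\tau\to T_t$ strongly.

Let $f$ be $\cos\omega(\psi)$ or $\sin\omega(\psi)$. Such functions span a dense subspace. They are admissible for large $\tau$, with $Q\le C\zeta^{1/2}$. The rescaled equation \eqref{kpz} has viscosity $\nu\tau^{-1/3}\to0$. By (B), Lemma \ref{ring}, and dominated convergence,
\[
G\to G^0=z\int_0^\infty e^{-zt}T_tf\,dt\quad\text{in }L^2 .
\]
Put $\tilde G=\zeta(\zeta-\tilde L)^{-1}E_\tau f$. Proposition \ref{compare} shows that $\la g,\tilde G-G\ra\to0$ whenever $g\in\cS$ and $\|g\|_4+\|K^{3/2}g\|$ stays bounded. Since $K$ is at most twice the number operator, this applies to $g=E_\tau f'$ for any $f'$ of the same form as $f$. Hence $\tilde G\to G^0$ weakly. By Lemma \ref{fock} it also applies to $g=\tilde G$. Hence $\|\tilde G\|\to\|G^0\|$, and the convergence is strong.

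By \eqref{dbound} and \eqref{speed}, $\|T_t^\tau f-T_s^\tau f\|^2\le C|t-s|^{4/3}+o(1)$ on compact time intervals. Thus $T_t^\tau f-T_tf$ is bounded and asymptotically equicontinuous, and its Laplace transform tends to zero for each $z>0$. Linear combinations of the functions $e^{-zt}$ are dense in $L^1(\R_+)$, so $T_t^\tau f\to T_tf$. The claim follows by density.

The Markov property now gives convergence of the joint characteristic functions of the smeared slope fields at finitely many times. By \eqref{speed} the same holds on $\Z$. The one-time marginals are Gaussian, so the covariances converge as well. This is \eqref{Slim} for convolutions of two functions in $C_c^\infty$. It extends to Schwartz functions by approximation in the norm $\|\hat\psi\|_1$, because the Fourier transform of $S(\cdot,t)$ is bounded by one.

It remains to recover the height from its slope. The stationary sequence $Y_j=\mathsf h_j(t)-\mathsf h_j(0)-t/3$ has mean zero, and its covariance is summable by \eqref{speed}. Since $Y_j-Y_{j-1}=u_j(t)-u_j(0)$, its spectral density is
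\[
k^2d_k(t)/\sigma_k^2\le C(1+t)^{4/3}.
\]
Let $\fh^\tau$ be the rescaled height. Let $\theta_{x,r}$ be a fixed smooth compactly supported probability density, centered at $x$ and dilated by $r$. The spectral bound gives $\|(\fh_t^\tau-\fh_0^\tau,\theta_{0,r})\|^2\le C_t/r$ for $r\ge1$. Therefore $\fh_t^\tau(x)$ differs in $L^2$ by at most $C_t(\delta^{1/2}+r^{-1/2})+o(1)$ from
\[
(\fh_t^\tau,\theta_{x,\delta}-\theta_{0,r})+(\fh_0^\tau,\theta_{0,r}-\theta_{0,\delta}).
\]
This expression is a sum of smeared slope fields, for which convergence has been shown. The corresponding expression for $\fh$ tends to $\fh_t(x)$ as $\delta\to0$ and $r\to\infty$. Indeed, $\fh_t-\fh_0$ has mean zero \cite{BR}. It is stationary and ergodic, being a factor of white noise and an independent, spatially mixing directed landscape \cite{DOV}. This completes the proof.
\end{proof}

\section{Nonzero slope}\label{s8}

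For general $\rho$ we use the centered variables $u_j-\rho$, which changes $\tilde L$ to $\tilde L+\rho\tilde A_0$. To follow the characteristic, we adjoin to the configuration an independent point $\mathsf y$, uniform on $\T$, which moves with velocity $-\rho$. All averages now include $\mathsf y$. The generators to be compared are
\[
\tilde L+\rho(\tilde A_0-\partial_{\mathsf y})\qquad\text{and}\qquad L+\rho(A_0-\partial_{\mathsf y}),\quad A_0F=\int_\T\eta(x)D_xF\,dx .
\]
The second generates $P_t$ composed with the shift $(h,\mathsf y)\mapsto(h(\cdot+\rho t),\mathsf y-\rho t)$. This shift preserves the measure and commutes with $P_t$. In admissible observables we replace $\psi$ by $\psi(\cdot-\mathsf y)$, which makes them invariant under the shift. We go through the changes in order, with constants now depending on $\rho$.

In Lemma \ref{fock} we include $\mathsf y$-derivatives in the seminorms of $\cS$ and expand in Fourier modes in $\mathsf y$. The new terms are antisymmetric derivations commuting with $K$ and $H_0$, so the proof is unchanged.

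In Section \ref{s3} the shift adds an antisymmetric term to $A$ in \eqref{weak}. It does not affect \eqref{energy} or \eqref{Gbound}. Lemma \ref{bismut} holds with the same $M_\kappa$, since its proof may be applied to the shifted $F$, which has the same norm.

In Lemma \ref{stream} we must also represent $A_0-\tilde A_0$. We have $A_0F=\sum_j\eta(\mathsf s_j)\nabla_jF$. Its wavelet terms are treated as before, with the constant $(\mathsf s_j,e_\alpha)$ in place of $\eta(\gamma_{\alpha j})$. The remaining part of $\la(\tilde A_0-A_0)F,\phi\ra$ is $\sum_{i,j}E_{j-i}\,\E[\partial_iF\partial_j\phi]$, where $\sum E_js^j=3e(s)$. By \eqref{ediv} this symbol is $(1-s)(1-s^{-1})$ times a Laurent polynomial which is odd under $s\mapsto1/s$. So the only change is that bounded constants are added to the coefficients $\eta(\gamma_m)$. The estimates \eqref{trunc} and \eqref{ell}, and the bounds on the $c_i$, are unaffected.

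In Section \ref{s5} the point $\mathsf y$ is a parameter. The new $\cJ_t$ is the old one applied to a shifted field, and shifting preserves $\cM$ and all sizes. Thus Lemmas \ref{size}--\ref{start} and Proposition \ref{compare} hold as stated.

In \eqref{dk} we replace $\cos kj$ by $\cos k(j+\rho t)$. Then $k^2d_k^{(n)}$ is the mean square increment of the Fourier mode seen from $\mathsf y$. This is a stationary process, so \eqref{dprop} persists. The formulas for $\tilde\Delta$ and $\Delta$ are unchanged, and Theorem \ref{T1} follows.

In Section \ref{s7} we put $\eta(\mathsf y+x)=\epsilon^{1/2}\omega(\epsilon x)$, work in $L^2(\omega,\mathsf y/n)$, and let $E_\tau$ condition on $(u,\mathsf y)$. The proof gives $T_t^\tau f\to T_tf$ for functions $f$ of $\omega$ alone, and hence convergence of the slope field seen from $\mathsf y-\rho\tau t$. Lattice translation invariance removes $\mathsf y$, up to a shift of less than one site. Finally, we take for $Y_j$ the centered version of $\mathsf h_{j-\lfloor\rho t\rfloor}(t)-\mathsf h_j(0)$, whose spectral density is at most $C(1+d_k(t))$. This proves Theorem \ref{T2} for every $\rho$.

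\begin{thebibliography}{99}\small

\bibitem{AJRS} T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Sepp\"al\"ainen, The Green's function of the parabolic Anderson model and the continuum directed polymer, arXiv:2208.11255.

\bibitem{BFP} J. Baik, P. L. Ferrari, S. P\'ech\'e, Convergence of the two-point function of the stationary TASEP, in: Singular Phenomena and Scaling in Mathematical Models, Springer, 2014.

\bibitem{BR} J. Baik, E. M. Rains, Limiting distributions for a polynuclear growth model with external sources, J. Stat. Phys. 100 (2000).

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, Analysis and Geometry of Markov Diffusion Operators, Springer, 2014.

\bibitem{BQS} M. Bal\'azs, J. Quastel, T. Sepp\"al\"ainen, Fluctuation exponent of the KPZ/stochastic Burgers equation, J. Amer. Math. Soc. 24 (2011).

\bibitem{BS} M. Bal\'azs, T. Sepp\"al\"ainen, Order of current variance and diffusivity in the asymmetric simple exclusion process, Ann. of Math. 171 (2010).

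\bibitem{BG} L. Bertini, G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, Comm. Math. Phys. 183 (1997).

\bibitem{Dau} I. Daubechies, Ten Lectures on Wavelets, SIAM, 1992.

\bibitem{DOV} D. Dauvergne, J. Ortmann, B. Vir\'ag, The directed landscape, Acta Math. 229 (2022).

\bibitem{EL} K. D. Elworthy, X.-M. Li, Formulae for the derivatives of heat semigroups, J. Funct. Anal. 125 (1994).

\bibitem{FS} P. L. Ferrari, H. Spohn, Scaling limit for the space-time covariance of the stationary totally asymmetric simple exclusion process, Comm. Math. Phys. 265 (2006).

\bibitem{GGP} L. Gr\"afner, M. Gubinelli, N. Perkowski, The infinitesimal generator of the KPZ fixed point, arXiv:2612.39570.

\bibitem{GP17} M. Gubinelli, N. Perkowski, KPZ reloaded, Comm. Math. Phys. 349 (2017).

\bibitem{GP18} M. Gubinelli, N. Perkowski, Energy solutions of KPZ are unique, J. Amer. Math. Soc. 31 (2018).

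\bibitem{GP20} M. Gubinelli, N. Perkowski, The infinitesimal generator of the stochastic Burgers equation, Probab. Theory Relat. Fields 178 (2020).

\bibitem{JM} M. Jara, G. R. Moreno Flores, Scaling of the Sasamoto-Spohn model in equilibrium, Electron. Commun. Probab. 24 (2019).

\bibitem{KPZ} M. Kardar, G. Parisi, Y.-C. Zhang, Dynamic scaling of growing interfaces, Phys. Rev. Lett. 56 (1986).

\bibitem{KS} J. Krug, H. Spohn, Kinetic roughening of growing surfaces, in: Solids Far from Equilibrium, Cambridge University Press, 1991.

\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau, Superdiffusivity of asymmetric exclusion process in dimensions one and two, Comm. Math. Phys. 244 (2004).

\bibitem{LNS} B. Landon, C. Noack, P. Sosoe, KPZ-type fluctuation exponents for interacting diffusions in equilibrium, Ann. Probab. 51 (2023).

\bibitem{MQR} K. Matetski, J. Quastel, D. Remenik, The KPZ fixed point, Acta Math. 227 (2021).

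\bibitem{MF} G. R. Moreno Flores, On the (strict) positivity of solutions of the stochastic heat equation, Ann. Probab. 42 (2014).

\bibitem{Pitt} L. D. Pitt, Positively correlated normal variables are associated, Ann. Probab. 10 (1982).

\bibitem{PS} M. Pr\"ahofer, H. Spohn, Exact scaling functions for one-dimensional stationary KPZ growth, J. Stat. Phys. 115 (2004).

\bibitem{QS} J. Quastel, S. Sarkar, Convergence of exclusion processes and the KPZ equation to the KPZ fixed point, J. Amer. Math. Soc. 36 (2023), and corrigendum.

\bibitem{QV} J. Quastel, B. Valk\'o, $t^{1/3}$ superdiffusivity of finite-range asymmetric exclusion processes on $\Z$, Comm. Math. Phys. 273 (2007).

\bibitem{SS} T. Sasamoto, H. Spohn, Superdiffusivity of the 1D lattice Kardar-Parisi-Zhang equation, J. Stat. Phys. 137 (2009).

\bibitem{Vi} B. Vir\'ag, The heat and the landscape I, arXiv:2008.07241.

\bibitem{Wu} X. Wu, The KPZ equation and the directed landscape, arXiv:2301.00547.

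\end{thebibliography}
\end{document}
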